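\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\X}{\mathfrak{X}}
\DeclareMathOperator{\area}{area}

\title{On Petrie's conjecture for actions of the two-torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let \(M\) be a smooth closed manifold with the integral cohomology ring of \(\CP^n\).
We show that \(p(M)=(1+x^2)^{n+1}\) if a two-dimensional torus acts smoothly and effectively on \(M\).
This proves Petrie's conjecture, in every dimension, for all tori other than the circle.
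\end{abstract}

\maketitle

\section{Introduction}

Manifolds on which a torus acts with few fixed points tend to resemble projective spaces.
For example, Wiemeler \cite{Wie} showed by localization that an oriented manifold with a circle action with exactly three fixed points has signature \(\pm1\) and at most two non-zero Pontrjagin numbers, just like a rational projective plane.
One would like to know how far such a resemblance goes.

\begin{question}
Suppose that a closed manifold has the cohomology of a projective space and carries a non-trivial smooth torus action. Does it have the Pontrjagin classes of that projective space?
\end{question}

We call a smooth closed manifold \(M\) a \emph{cohomology \(\CP^n\)} if \(H^*(M;\Z)=\Z[x]/(x^{n+1})\) with \(\deg x=2\).
Its Pontrjagin class is \emph{standard} if \(p(M)=(1+x^2)^{n+1}\).
For every \(n\geq3\) there are infinitely many homotopy \(\CP^n\)'s with non-standard Pontrjagin class.
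In 1972 Petrie \cite{Pe1} conjectured that none of them has continuous symmetry.

\begin{conjecture}\label{conj}
If a homotopy \(\CP^n\) admits a non-trivial smooth \(S^1\)-action, then its Pontrjagin class is standard.
\end{conjecture}

The conclusion has been established in the following cases (see \cite{De2} for further references).

\begin{enumerate}
\item The dimension satisfies \(n\leq4\) \cite{Dej,Jam}, or there are at most four fixed components (Wang, Yoshida, Tsukada--Washiyama and Masuda \cite{Mas}).
\item The action preserves a stable almost complex structure with \(c_1=(n+1)x\) \cite{Hat}.
\item A torus of rank \(r\) acts effectively, and \(r=n\) \cite{Pe2} or, more generally, \(n<4r-1\) (Dessai and Wilking \cite{DWk}).
\item A torus of rank two acts effectively, and \(n<12\) (Dessai and Wiemeler \cite[Theorem 7.6]{DWm}).
\end{enumerate}

In (3) the rank has to grow linearly with the dimension.
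The proof shows that the isotropy representations are those of a linear action, and for that conclusion the bound is optimal \cite{DWk}.
Our main result removes all dependence on the dimension.

\begin{theorem}\label{main}
Let \(M\) be a cohomology \(\CP^n\) with an effective smooth action of a torus of rank at least two.
Then the Pontrjagin class of \(M\) is standard.
\end{theorem}

No assumption is made on the fixed point set.
By surgery theory, the Pontrjagin class determines a homotopy \(\CP^n\), \(n\geq3\), up to finite ambiguity (see \cite[Section 1]{De2}). So we get

\begin{corollary}
For each \(n\geq3\), only finitely many diffeomorphism types of homotopy \(\CP^n\)'s admit an effective smooth action of a compact Lie group of rank at least two.
\end{corollary}

We do not prove Conjecture~\ref{conj} itself. By Theorem~\ref{main}, a counterexample would have symmetry rank exactly one.

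The fixed components of a \(T^2\)-action on \(M\) correspond to a finite set \(A\) of lattice points in the plane.
For a linear action the tangent weights are the differences of these points.
In general some differences are missing, and we measure this by a virtual representation at each point, the \emph{defect}.
We show that the defect is the same at all vertices of the convex hull of \(A\). This determines \(p_1(M)\).

The proof has two ingredients.
The first is a rigidity statement for the isotropy submanifolds which lie over two parallel lines.
It rests on integrality conditions of Schwarzenberger type, used in the spirit of P\'olya's theorem on integer-valued entire functions.
The second is an infinite descent in the plane, modelled on Kelly's proof of the Sylvester--Gallai theorem (see \cite{Cox}).
The passage from \(p_1(M)\) to \(p(M)\) is not new. It is Dessai's argument with twisted elliptic genera \cite{De1,De2}; compare \cite{DWm} for tori of rank two.

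Section~\ref{sec:prelim} recalls the fixed point theory of cohomology projective spaces and Dessai's vanishing theorem.
Section~\ref{sec:proof} contains the proof of Theorem~\ref{main}.

\section{Preliminaries}\label{sec:prelim}

From now on \(M\) is a cohomology \(\CP^n\) with an effective smooth action of \(T=T^2\). In particular \(n\geq2\).

\subsection{Equivariant cohomology and weights}

We write the character group \(\X=H^2(BT;\Z)\cong\Z^2\) additively and regard it as a lattice in the plane. All lines which we consider have rational direction.

Lift the action to the line bundle \(L\) with \(c_1(L)=x\) \cite{HY}, and let \(\tilde x\) be its equivariant Chern class.
For every subtorus, each fixed component is a cohomology projective space whose cohomology is generated by \(x\).
The weights of \(L\) at different components are different, and the Euler characteristics of the components add up to \(n+1\).
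See \cite[Chapter VII]{Bre}.

Let \(A\subset\X\) be the set of weights of \(L\) on \(M^T\).
For \(a\in A\) let \(F_a\) be the corresponding component, and put \(\mu(a)=\frac12\dim F_a+1\). Put \(\mu=0\) outside \(A\).
If \(\ell\) is a line with primitive direction \(u\) which meets \(A\), then the \(F_a\) with \(a\in A\cap\ell\) are the \(T\)-fixed components of a single component \(F_\ell\) of \(M^{\ker u}\). Moreover,
\[H_T^*(F_\ell;\Q)=H^*(BT;\Q)[\tilde x]\Big/\prod_{a\in A\cap\ell}(\tilde x-a)^{\mu(a)}.\]

Every component \(Y\) of the fixed set of a closed subgroup \(K\subset T\) is orientable.
Indeed, write \(K=K'\times K''\), where \(K''\) has odd order and \(K'\) is the product of a torus and a \(2\)-group.
Smith theory for the circle bundle of \(L\) shows that the components of \(M^{K'}\) have the mod \(2\) cohomology of complex projective spaces, and \(K''\) gives the normal bundle of \(Y\) in such a component a complex structure.
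So the localization formula \cite{AB} applies to \(Y\).

For \(a\in A\) and \(0\neq v\in\X\), let \(w_a(v)=w_a(-v)\) be the multiplicity of \(v\) in the complexified tangent representation at a point of \(F_a\). Define
\[\delta_a(v)=\mu(a+v)+\mu(a-v)-w_a(v),\qquad e_a(v)=\sum_{k\geq1}\delta_a(kv).\]
We call \(\delta_a\) the \emph{defect} at \(a\). It vanishes for linear actions.
Parts (1) and (3) of the next lemma are essentially due to Petrie \cite[Theorem 2.8]{Pe1}.

\begin{lemma}\label{basic}
Let \(a\in A\) and \(0\neq v\in\X\), and let \(Y\) be the component of \(M^{\ker v}\) containing \(F_a\).
\begin{enumerate}
\item We have \(e_a(v)\geq0\). If \(e_a(v)=0\), then \(F_b\subset Y\) for all \(b\in A\cap(a+\Z v)\). If \(w_a(v)>0\), then \(F_b\subset Y\) for at least one such \(b\neq a\).
\item If \(F_b\subset Y\) and \(y\notin\Z v\), then
\[\sum_{k\in\Z}\delta_a(y+kv)=\sum_{k\in\Z}\delta_b(y+kv),\]
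and the same holds with \(w\) in place of \(\delta\).
\item If \(v\) is primitive, then \(\sum_{k\geq1}\delta_a(kv)=0\) and \(\sum_{k\geq1}\delta_a(kv)\log k=0\).
\end{enumerate}
\end{lemma}
\begin{proof}
Let \(B\) be the set of \(b\neq a\) with \(F_b\subset Y\). Then \(B\subset a+\Z v\), because \(\ker v\) acts on \(L|_Y\) by a single character. Localization gives
\[\int_Y(\tilde x-a)^{\mu(a)-1}\prod_{b\in B}(\tilde x-b)^{\mu(b)}=\pm\frac{\prod_{b\in B}(a-b)^{\mu(b)}}{\prod_{k\geq1}(kv)^{w_a(kv)}}.\]
This is a non-zero polynomial, so \(\sum_{k\geq 1}w_a(kv)\leq\sum_{b\in B}\mu(b)\). Part (1) follows.
If \(v\) is primitive, then \(Y=F_\ell\) for the line \(\ell\) through \(a\) with direction \(v\). The integral is then \(\pm1\), which gives (3).
Finally, the tangent representations of \(\ker v\) are constant along \(Y\). This gives (2) for \(w\), and (2) for \(\delta\) follows because \(b-a\in\Z v\).
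\end{proof}

We shall use the following consequences without further comment.
\begin{itemize}
\item If \(w_a(v)\neq0\) or \(\delta_a(v)\neq0\), then \(a+\Z v\) contains a second point of \(A\). As the action is effective, \(A\) does not lie on a line.
\item If \(\delta_a(v)>0\), then \(a+v\in A\) or \(a-v\in A\).
\item Suppose that \(a\) and \(b\) are the only points of \(A\) in \(a+\Z(b-a)\). Then \(\delta_a(b-a)=e_a(b-a)\geq0\). If this number vanishes, then so does \(\delta_b(a-b)\), as one sees by computing \(\dim Y\) at \(F_a\) and at \(F_b\). We then call the pair \((a,b)\) \emph{regular}, and otherwise \emph{defective}.
\end{itemize}

\subsection{Dessai's vanishing theorem}

The following statement is the constant term of the vanishing theorem for twisted elliptic genera in \cite[Section 3]{De1}; see also the proof of \cite[Theorem 5.3]{De2}.
We denote a generator of \(H^2(BS^1;\Z)\) by \(z\).

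\begin{theorem}[Dessai]\label{dessai}
Let \(S^1\) act non-trivially on the cohomology projective space \(M\).
Let \(V\) and \(W\) be sums of equivariant complex line bundles, with non-equivariant Chern roots \(v_i\) and \(w_j\).
Assume that \(c_1(V)\equiv w_2(M)\) and \(c_1(W)\equiv0\) modulo \(2\), and that
\(p_1^{S^1}(V\oplus W)-p_1^{S^1}(M)=Iz^2\) with \(I<0\). Then
\[\Big\langle\hat A(M)\prod_i\sinh\frac{v_i}2\prod_j\cosh\frac{w_j}2,[M]\Big\rangle=0.\]
\end{theorem}

\section{The proof of Theorem \ref{main}}\label{sec:proof}

By a \emph{vertex} we mean a vertex of the convex hull of \(A\).
The heart of the paper is the following result.

\begin{proposition}\label{vertices}
The defect \(\delta_a\) is the same at all vertices \(a\).
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{main}, assuming Proposition~\ref{vertices}]
We may restrict the action to a two-dimensional subtorus. The class
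\[p_1^T(M)-\sum_{b\in A}\mu(b)(\tilde x-b)^2\]
is a polynomial of degree at most two in \(\tilde x\) over \(H^*(BT;\Q)\).
Its restriction to a point of \(F_a\), which is its value at \(\tilde x=a\), equals \(-\frac12\sum_v\delta_a(v)v^2\).
There are at least three vertices, so the polynomial is constant.
Hence
\[p_1^T(M)=(n+1)(\tilde x-c)^2+\gamma\]
with \(c\in\X\otimes\Q\) and \(\gamma\in H^4(BT;\Q)\).
After passing to a finite cover of \(T\) and twisting \(L\) by a character, we may assume that \(c=0\).

Choose \(a\in A\) and a circle in the kernel of \(a\).
On this circle \(\gamma\) is the sum of the squares of the tangent weights at \(F_a\), so it is a positive multiple of \(z^2\).
Since \(w_2(M)\equiv(n+1)x\), Theorem~\ref{dessai} applies to
\[V=L^2\oplus(n-3-2k)L,\qquad W=2kL,\qquad 0\leq 2k\leq n-3.\]
The \(k\)-th of the resulting relations determines the component of \(\hat A(M)\) of degree \(4(k+1)\) from the lower ones.
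The same relations hold for \(\CP^n\). So \(p_j(M)\) is standard for \(2j<n\).
For even \(n\) the signature theorem determines \(p_{n/2}(M)\).
\end{proof}

It remains to prove Proposition~\ref{vertices}.

\subsection{Defective lines}

The \emph{ends} of a line \(\ell\) which meets \(A\) are the extreme points of \(A\cap\ell\). The other points of \(A\cap\ell\) are \emph{inner} points.
The \emph{length} of \(\ell\) is the distance between its ends.
We call \(\ell\) \emph{defective} if its ends are distinct and form a defective pair.

\begin{lemma}\label{near}
Let \(\ell\) be a line through \(a\in A\) with primitive direction \(u\), and suppose that \(\delta_a\) does not vanish on \(\Z u\).
Then the smallest distance from \(a\) to another point of \(A\cap\ell\) is less than one fifth of the largest.
\end{lemma}
\begin{proof}
Identify \(\Z u\) with \(\Z\). Let \(5m\) be the largest distance, and suppose that all distances are at least \(m\).
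Then \(\delta_a(k)\leq0\) for \(0<k<m\), and \(\delta_a(k)=0\) for \(k>5m\).
Extend \(\delta_a\) by zero to \(\Q\) and put \(e_a(y)=\sum_{j\geq1}\delta_a(jy)\) for rational \(y>0\). This is the value of \(e_a\) at the numerator of \(y\), so it is non-negative.

Let \(G(s)=\max(\log s,0)\) and \(\varphi(s)=G(s)-G(s/2)-G(s/3)\).
Then \(\varphi>0\) on \((1,5]\), and \(\sum_{j\geq1}\varphi(s/j)=G(s)\) for \(0<s\leq5\).
By Lemma~\ref{basic}(3),
\[\sum_{m<y\leq5m}\varphi(y/m)\,e_a(y)=\sum_{k\geq1}\delta_a(k)\,G(k/m)=\sum_{0<k<m}\delta_a(k)\log(m/k).\]
All terms on the left are non-negative and all terms on the right are non-positive, so they all vanish.Hence \(\delta_a(k)=0\) for positive \(k\neq m\), and by Lemma~\ref{basic}(3) also for \(k=m\). This is a contradiction.
\end{proof}

In particular, a defective line with ends \(a\) and \(a+v\) has inner points at distance less than \(|v|/5\) from each end.
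At an inner point \(c\) we have \(\delta_c(v)=0\), whereas \(\delta_a(v)>0\).

Below, the linear part of an affine function \(\lambda\) is also denoted by \(\lambda\).

\begin{lemma}\label{alt}
Let \(\ell\) be a line with primitive direction \(u\) which meets \(A\).
Let \(\lambda\) be an affine function with zero set \(\ell\) such that \(|\lambda|<2\) on \(A\), and let \(b\in A\) satisfy \(\lambda(b)=1\).
Then one of the following holds.
\begin{enumerate}
\item For every \(a\in A\cap\ell\) there is \(c\in A\) with \(|\lambda(c)|=1\) and \(\delta_a(c-a)>0\).
\item For every \(a\in A\cap\ell\) the defects \(\delta_a\) and \(\delta_b\) agree on \(\Z u\).
\end{enumerate}
If \(\ell\) is defective, then \textup{(1)} holds.
\end{lemma}
\begin{proof}
Let \(a\in A\cap\ell\). The defect \(\delta_a\) is supported in \(|\lambda|<2\), so \(\delta_a(v)=e_a(v)\geq0\) whenever \(\lambda(v)=1\).
By Lemma~\ref{basic}(2) for \(F_\ell\), the sum of these numbers does not depend on \(a\).
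So if (1) fails, they vanish for all \(a\).

Put \(\Delta=b-a\). Then \(e_a(\Delta)=0\), and Lemma~\ref{basic}(2) applies to \(a\), \(b\) and \(\Delta\).
For \(y\in\Z u\) let \(\alpha(y)=\delta_b(y+\Delta)\) and \(\beta(y)=\delta_b(y+2\Delta)\).
Since \(\delta_b\) is supported in \(|\lambda|<3\), we get
\[\delta_a(y)-\delta_b(y)=\alpha(y)+\alpha(-y)+\beta(y)+\beta(-y)\qquad(y\neq0),\]
as well as \(\beta(y)=e_b(y+2\Delta)\geq0\) and \(\alpha(y)+\beta(2y)=e_b(y+\Delta)\geq0\).
The first identity of Lemma~\ref{basic}(3), at \(a\) and at \(b\), yields
\[\sum_{y\neq0}\bigl(\alpha(y)+\beta(2y)\bigr)+\sum_{y\notin2\Z u}\beta(y)=0.\]
So all these terms vanish. The second identity then reads \(\log2\cdot\sum_{y\neq0}\beta(2y)=0\).
Thus \(\alpha(y)=\beta(y)=0\) for \(y\neq0\), which proves (2).
On a defective line (2) is impossible, by the remark before the lemma.
\end{proof}

\subsection{Two parallel lines}

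We need an arithmetic lemma.

\begin{lemma}\label{arith}
Let \(t^N-\epsilon=g(t)k(t)\), where \(\epsilon=\pm1\) and \(g,k\in\Q[t]\) are monic.
Suppose that \(\sum_{g(\zeta)=0}B(\zeta)\in\Z\) for every integer-valued polynomial \(B\) of degree less than \(N\).
Then \(g\) or \(k\) divides \(t^2-1\).
\end{lemma}
\begin{proof}
The sum of \(B\) over all roots of \(t^N-\epsilon\) is \(NB(0)\), so the hypothesis also holds for \(k\).
Suppose that both factors have non-real roots, and let \(S\) be the smaller of the two sets of non-real roots.
Then \(m=|S|\) is even, \(N-m\geq m\), and \(\sum_{\zeta\in S}B(\zeta)\in\Z\).
Moreover \(N-m\geq3\), because \(t^4+1\) is irreducible.

Let \(B_j(t)=\frac1{j!}\prod(t-i)\), where \(i\) runs through the first \(j\) terms of \(0,1,-1,2,-2,\dots\). These polynomials are integer-valued.
For \(\zeta\in S\) we have \(|B_3(\zeta)|\leq\frac13\), and \(|B_{j+1}(\zeta)|<\frac j{j+1}|B_j(\zeta)|\) for \(j\geq3\).
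Hence \(|B_j(\zeta)|<1/m\) for all \(j\geq N-m\).
Therefore \(\sum_{\zeta\in S}B_j(\zeta)=0\) for \(N-m\leq j<N\). Equivalently,
\[\sum_{\zeta\in S}B_{N-m}(\zeta)\,\zeta^i=0\qquad(0\leq i<m).\]
The Vandermonde determinant now gives \(B_{N-m}(\zeta)=0\), which is absurd.
\end{proof}

\begin{lemma}\label{two}
Let \(\ell_0\) be a defective line with ends \(a\) and \(a'=a+v\).
Let \(\lambda\) be an affine function with zero set \(\ell_0\) such that \(|\lambda|<2\) and \(\lambda\neq-1\) on \(A\).
Let \(\ell_1=\{\lambda=1\}\) and \(b\in A\cap\ell_1\).
\begin{enumerate}
\item If \((a,b)\) is regular, then \(\delta_b(v)>0\).
\item If \((a,b)\) is regular and \(b\) is an end of \(\ell_1\), then \(\ell_0\) and \(\ell_1\) have the same length.
\item If \(\ell_1\) is not longer than \(\ell_0\), then every pair consisting of an end of one of the lines and an inner point of the other is defective.
\end{enumerate}
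\end{lemma}
\begin{proof}
Let \(u\) be the primitive direction of the lines.
Let \(K\) be the common kernel of the characters \(y\) with \(\lambda(y)\in\Z\), and let \(Y\) be the component of \(M^K\) containing \(F_{\ell_0}\).
The only points of \(A\) with \(\lambda\in\Z\) lie on \(\ell_0\cup\ell_1\).
So the normal bundle \(E_0\) of \(F_{\ell_0}\) in \(Y\) has a complex structure whose weights at \(c\in A\cap\ell_0\) are the \(d-c\) with \(d\in A\cap\ell_1\), with multiplicities \(w_c(d-c)\).

If \(E_0=0\), then all pairs \((c,d)\) are defective and there is nothing to prove.
Otherwise \(Y^{\ker u}=F_{\ell_0}\sqcup F_{\ell_1}\), and the normal bundle \(E_1\) of \(F_{\ell_1}\) has an analogous description.
Let \(r_i>0\) be the rank of \(E_i\), and let \(N_i\) be the sum of \(\mu\) over \(A\cap\ell_i\).
Lemma~\ref{alt} gives \(r_0<N_1\).

\smallskip
\emph{Step 1: a factorization.}
Twist \(L\) so that \(0\in A\cap\ell_0\), fix \(\Delta\in A\cap\ell_1\), and put \(s=\tilde x\) and \(t=\tilde x-\Delta\).
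Define homogeneous elements of \(\Q[s,t,u]\) by
\[f_0(s)=\prod_{c\in A\cap\ell_0}(s-c)^{\mu(c)},\qquad f_1(t)=\prod_{d\in A\cap\ell_1}(t-(d-\Delta))^{\mu(d)}.\]
Up to sign, the equivariant Euler class of \(E_0\) is represented by a homogeneous polynomial \(g_0\) of degree \(r_0\) which is monic in \(t\).
That of \(E_1\) is represented by a homogeneous polynomial \(g_1\) of degree \(r_1\) which is monic in \(s\).

For \(\phi\in\Q[s,t,u]\), localization with respect to \(\ker u\) shows that
\[\int_{F_{\ell_0}}\frac\phi{g_0}\pm\int_{F_{\ell_1}}\frac\phi{g_1}\in\Q[u,\Delta].\]
Expand both integrals in descending powers of \(\Delta\).
Up to sign, the coefficient of \(\Delta^{-1}\) in the first is the coefficient \(R_0(\phi)\) of \(s^{N_0-1}t^{r_0-1}\) in the class of \(\phi\) in \(\Q[s,t,u]/(f_0,g_0)\).
Here we use the \(\Q[u]\)-basis \(s^it^j\) with \(i<N_0\) and \(j<r_0\).
The second integral gives an analogous functional \(R_1\) for \((f_1,g_1)\), and thus \(R_0=\pm R_1\).
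The pairing \(R_i(\phi\psi)\) is non-degenerate on the quotient by \((f_i,g_i)\). Therefore
\[(f_0,g_0)=(f_1,g_1).\]
Comparing Hilbert series, we get \(\{N_0,r_0\}=\{N_1,r_1\}\) as multisets.
Since \(r_0<N_1\), this means \(N_0=N_1=:N\) and \(r_0=r_1<N\).
So \(g_1\) is a scalar multiple of \(g:=g_0\), and
\begin{equation}\label{factor}
f_1(t)-\epsilon f_0(s)=g\,k
\end{equation}
for some \(0\neq\epsilon\in\Q\) and some non-constant homogeneous polynomial \(k\).

\smallskip
\emph{Step 2: integrality.}
At \(u=0\) we have \(g=\prod_{\zeta\in S}(t-\zeta s)\), where \(S\) is a set of \(N\)-th roots of \(\epsilon\).
So the total Chern class of \(E_0\) is \(\prod_{\zeta\in S}(1+(\zeta-1)x)\).
Since \(H^*(F_{\ell_0};\Z)=\Z[x]/(x^N)\) and \(r_0<N\), the \(\zeta\) are algebraic integers.
The same argument for \(E_1\) shows that the \(\zeta^{-1}\) are algebraic integers. Hence \(\epsilon=\pm1\).

The group \(K^0(F_{\ell_0})\) has the basis \((L-1)^j\), \(0\leq j<N\), and
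\[\operatorname{ch}(E_0\otimes L)=\sum_{\zeta\in S}e^{\zeta x}=\sum_{j<N}\sum_{\zeta\in S}\binom\zeta j(e^x-1)^j.\]
Thus \(\sum_{\zeta\in S}\binom\zeta j\in\Z\) for \(j<N\).
By Lemma~\ref{arith}, one of the factors \(g\) and \(k\), say \(\sigma\), reduces at \(u=0\) to \(t-s\), \(t+s\) or \(t^2-s^2\).

\smallskip
\emph{Step 3: the two possible shapes.}
Now put \(u=1\), and use \(s\) and \(t\) as coordinates on \(\ell_0\) and \(\ell_1\).
For \(c\in A\cap\ell_0\) and \(d\in A\cap\ell_1\), the multiplicity of \(d\) as a root of \(g(c,\cdot)\) is \(w_c(d-c)\).
By \eqref{factor}, its multiplicity as a root of \(k(c,\cdot)\) is \(\delta_c(d-c)\).
The same holds with the two lines interchanged.
In particular, \((c,d)\) is regular if and only if \(k(c,d)\neq0\), and in that case \(g(c,d)=0\).

Say that \(c\) and \(d\) \emph{correspond} if \(\sigma(c,d)=0\). By \eqref{factor} there are two cases.
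\begin{itemize}
\item If \(\sigma\) is linear, the correspondence is an isometry from \(A\cap\ell_0\) onto \(A\cap\ell_1\) which preserves \(\mu\).
\item If \(\sigma\) is quadratic, we translate the coordinates so that \(\sigma=t^2-s^2-C\).
Then \(f_0(s)=\psi(s^2)\) and \(f_1(t)=\epsilon\psi(t^2-C)\) for a polynomial \(\psi\).
So \(g\) and \(k\) are even in \(s\), and \(a'=-a\).
\end{itemize}
In both cases every point corresponds to some point of the other line, ends correspond only to ends, and inner points only to inner points.

\smallskip
\emph{Step 4: conclusion.}
Let \((a,b)\) be regular. Lemma~\ref{basic}(2) for the coset \(v+\Z(b-a)\) reads
\begin{equation}\label{transport}
\delta_a(v)+\delta_a(b+v-a)+\delta_a(b-v-a)=\delta_b(v)+\delta_b(a'-b),
\end{equation}
and the same holds with \(w\) in place of \(\delta\).
The terms on the left are non-negative and \(\delta_a(v)>0\).
So (1) is clear if \(\delta_b(a'-b)=0\). This is the case for quadratic \(\sigma\), because then \(k(a',b)=k(a,b)\neq0\).

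Suppose that \(\sigma\) is linear and \(\delta_b(a'-b)>0\).
If \(\sigma=k\), then \(b\) corresponds to \(a'\). If \(\sigma=g\), then \(b\) corresponds to \(a\).
Either way \(b\) is an end of \(\ell_1\), and the other end is \(b'=b\pm v\).
The numbers \(\delta_b(a'-b)\) and \(\delta_a(b'-a)\) are both \(1\) in the first case, and both \(\mu(a')\) in the second.
They cancel in \eqref{transport}, and (1) follows.

Part (2) is clear for linear \(\sigma\).
If \(\sigma\) is quadratic, then \(\sigma(a,b)=0\), so \(\sigma=g\).
Both lines have inner points, so \(a\) and \(b\) have non-zero coordinates.
It follows that \(\mu(b)=w_a(b-a)=1\), and hence \(\mu(a')=\mu(a)=1\) and \(w_a(v)=0\).
On the other hand \(w_b(a'-b)=1\).
By \eqref{transport} for \(w\), one of \(b\pm v\) is a root of \(g(a,\cdot)\). So it is the other end \(-b\) of \(\ell_1\), which proves (2).

If \(\sigma=g\), then regular pairs correspond, and (3) follows.
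If \(\sigma=k\), then \(a\) forms a regular pair with an inner point \(d\) of \(\ell_1\).
By (1), \(d+v\) or \(d-v\) lies in \(A\), so \(\ell_1\) is longer than \(\ell_0\). This proves (3).
\end{proof}

\subsection{A triangle of maximal area}

Let \(\mathcal B\) be the set of defective lines which have a vertex as an end. We shall show that \(\mathcal B\) is empty.
Assume the contrary. Normalize area so that the largest triangle spanned by the two ends of a line in \(\mathcal B\) and a point of \(A\) has area \(1\).

\begin{lemma}\label{triangle}
There is a triangle \(p_1,p_2,p_3\in A\) of area \(1\) such that any two of the \(p_i\) are the ends of a line in \(\mathcal B\).
In particular, at least two of the \(p_i\) are vertices.
\end{lemma}
\begin{proof}
Choose a line in \(\mathcal B\) which realizes the maximum. Let \(p\) and \(q\) be its ends, where \(p\) is a vertex.
By Lemma~\ref{alt} there is \(q'\in A\) at maximal distance from this line with \(\delta_p(q'-p)>0\).
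The ends of the line \(pq'\) are \(p\) and \(q'\), so it lies in \(\mathcal B\).

Use affine coordinates with \(p=(0,0)\), \(q=(1,0)\) and \(q'=(0,1)\). By maximality, \(A\subset[-1,1]^2\).
The two coordinates cannot both attain the value \(-1\) on \(A\).
Otherwise the midpoint of two points attaining these values would have non-positive coordinates, and \(p\) would not be a vertex.
By symmetry we may assume that the second coordinate \(\lambda\) is greater than \(-1\) on \(A\).
So Lemma~\ref{two} applies to \(\ell_0=pq\) and \(\ell_1=\{\lambda=1\}\).

Let \(b\) be an end of \(\ell_1\); it is a vertex.
If \((p,b)\) and \((q,b)\) are both defective, put \(r=b\).
Otherwise Lemma~\ref{two}(1) and (2) show that \(\ell_1\) lies in \(\mathcal B\) and has the same length as \(\ell_0\).
Then maximality forces \(\lambda\geq0\) on \(A\), so \(q\) is a vertex.
In this case let \(r\) be an inner point of \(\ell_1\). By Lemma~\ref{two}(3), the pairs \((p,r)\) and \((q,r)\) are defective.

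In both cases the triangle \(pqr\) has area \(1\), and the line \(pr\) lies in \(\mathcal B\) and has the ends \(p\) and \(r\).
By maximality \(q\) is at maximal distance from \(pr\), just as \(r\) is from \(pq\).
So \(q\) and \(r\) are the ends of the line \(qr\). One of them is a vertex, so \(qr\in\mathcal B\).
\end{proof}

Let \(\lambda_1,\lambda_2,\lambda_3\) be the barycentric coordinates of this triangle, and put \(c_i=-\min_A\lambda_i\).
By maximality,
\begin{equation}\label{box}
|\lambda_i|\leq1\quad\text{on }A.
\end{equation}
The area of a triangle is the absolute value of the determinant of the barycentric coordinates of its corners.

\begin{lemma}\label{areabound}
If \(q\) is a vertex and \(\delta_q(v)>0\), then \(\area(q,q+v,c)\leq1\) for all \(c\in A\).
\end{lemma}
\begin{proof}
We may assume that \(q+v\in A\). Apply Lemma~\ref{alt} to the line through \(q\) and \(q+v\), and to a point \(b\in A\) at maximal distance from it.

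In case (1) there is a line in \(\mathcal B\) whose ends are \(q\) and a point at that maximal distance. The claim then holds by our normalization.

In case (2) we have \(\delta_b(v)>0\), so \(b+v\) or \(b-v\) lies in \(A\).
Then the convex hull of \(A\) contains a parallelogram of area \(2\area(q,q+v,b)\).
By \eqref{box} it lies in the triangle \(\{\lambda_1,\lambda_2,\lambda_3\leq1\}\), which has area \(4\).
A parallelogram inside a triangle has at most half its area, and the claim follows.
\end{proof}

\begin{lemma}\label{caps}
At most one of \(c_1,c_2,c_3\) exceeds \(\frac34\).
\end{lemma}
\begin{proof}
Suppose that \(c_1,c_2>\frac34\). Choose vertices with barycentric coordinates
\[q=(-c_1,\alpha_2,\alpha_3),\qquad q'=(\beta_1,-c_2,\beta_3).\]
By \eqref{box} we have \(\alpha_2,\alpha_3\geq c_1\) and \(\beta_1,\beta_3\geq c_2\).
The determinants \(D_i=\det(q,p_i,q')\) are
\[D_1=-\alpha_2\beta_3-\alpha_3c_2,\qquad D_2=-c_1\beta_3-\alpha_3\beta_1,\qquad D_3=\alpha_2\beta_1-c_1c_2.\]
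In particular \(D_1,D_2<-\frac98\).

First assume that \(c_3\leq\frac34\).
Then Lemma~\ref{two} applies to \(\ell_0=p_1p_2\) and \(\lambda=\lambda_3/\alpha_3\), and \(q\) is an end of \(\ell_1\).
By parts (2) and (3) of that lemma, \(q\) forms a defective pair with \(p_1\) or with an inner point of \(\ell_0\).
But \(\area(q,c,q')>1\) for every point \(c\) of the segment \(p_1p_2\). This contradicts Lemma~\ref{areabound}.

Now assume that \(c_3>\frac34\). After interchanging the indices \(2\) and \(3\) if necessary, we have \(\alpha_3\geq\alpha_2\). Then
\[|D_2+D_3|=c_1(\beta_3+c_2)+\beta_1(\alpha_3-\alpha_2)>1.\]
Put \(\Delta=p_2-q\) and \(v=p_3-p_2\). Lemma~\ref{areabound} gives
\begin{equation}\label{neg}
\delta_q(k\Delta)\leq0\quad(k\geq1),\qquad\delta_q(v+\Delta)\leq0,\qquad\delta_q(v+2\Delta)\leq0.
\end{equation}
The first inequality uses \(|D_2|>1\), and the third uses \(|D_2+D_3|>1\).
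Since \(v+\Delta=p_3-q\), the second is the analogue of the first with the indices \(2\) and \(3\) interchanged.

It follows that \(e_q(\Delta)=0\), so Lemma~\ref{basic} yields
\[\sum_k\delta_{p_2}(v+k\Delta)=\sum_k\delta_q(v+k\Delta).\]
We have \(\lambda_1(v+k\Delta)=kc_1\) and \(2c_1>1\).
Hence the terms on the left vanish for \(|k|\geq2\), and for \(k=\pm1\) they are values of \(e_{p_2}\) and so are non-negative.
The term with \(k=0\) is positive.

Thus \(\delta_q(v+k\Delta)>0\) for some \(k\), and one of the points \(q\pm(v+k\Delta)\) lies in \(A\).
Since \(-c_1\leq\lambda_1\leq1\) on \(A\), we have \(k\in\{0,1,2\}\) for the plus sign and \(k\in\{0,-1,-2\}\) for the minus sign.
The last three points have \(\lambda_2>1\), and \(q+v\) has \(\lambda_3>1\).
The two remaining cases are excluded by \eqref{neg}. This is a contradiction.
\end{proof}

\subsection{The descent}

By Lemmas~\ref{triangle} and~\ref{caps} we may number the \(p_i\) so that \(c_1,c_2\leq\frac34\) and \(p_1\) is a vertex.

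Call a line through \(p_1\) \emph{admissible} if \(\delta_{p_1}\) does not vanish on the multiples of its primitive direction, and \(|\lambda_3|=\tau|\lambda_2|\) along the line with \(0<\tau\leq\frac14\).
We call \(\tau\) its \emph{slope}.
Admissible lines through \(p_2\) are defined in the same way, with the indices \(1\) and \(2\) interchanged.
There are only finitely many admissible lines.

\smallskip
\emph{There is an admissible line.}
The defective line \(p_2p_3\) has an inner point \(c=(0,1-t,t)\) with \(0<t<\frac15\).
The vertex \(p_1\) is an end of the parallel line \(\{\lambda_1=1\}\).
By \eqref{box} for \(\lambda_2\), this line is not longer than \(p_2p_3\).
So Lemma~\ref{two}(3) shows that \((c,p_1)\) is defective.
Hence the line \(p_1c\) is admissible, with slope \(t/(1-t)<\frac14\).

\smallskip
\emph{For every admissible line there is one of smaller slope.}
By symmetry, let the given line pass through \(p_1\), and let \(\tau\) be its slope.
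Its points are \((1-t\mp\tau t,\,t,\,\pm\tau t)\), with one fixed choice of sign.
By \eqref{box}, those which lie in \(A\) have \(0\leq t\leq1\).
So Lemma~\ref{near} provides a point \(b\in A\) on the line with \(0<t<\frac15\).

Then \(\lambda_1(b)>\frac34\geq c_1\). Hence Lemma~\ref{two} applies to \(\ell_0=p_2p_3\) and \(\lambda=\lambda_1/\lambda_1(b)\).
The points \(b\pm(p_3-p_2)\) do not lie in \(A\), because \(\lambda_2\) takes the values \(t-1<-c_2\) and \(t+1>1\) at them.
By Lemma~\ref{two}(1), the pair \((p_2,b)\) is defective.
So the line \(p_2b\) is admissible, and its slope satisfies
\[0<\frac{\tau t}{\lambda_1(b)}<\frac4{15}\,\tau.\]

\smallskip
These statements contradict the finiteness of the set of admissible lines. Therefore \(\mathcal B\) is empty.

\begin{proof}[Proof of Proposition~\ref{vertices}]
Fix a primitive \(u\in\X\) and a vertex \(a\).
Apply Lemma~\ref{alt} to the line through \(a\) with direction \(u\), and to a point \(b\in A\) at maximal distance from it.
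Case (1) would produce a line in \(\mathcal B\). So \(\delta_a\) and \(\delta_b\) agree on \(\Z u\).

The convex hull of \(A\) has two supporting lines with direction \(u\).
Each of them contains a vertex and is at maximal distance from the other.
So the defect has the same restriction to \(\Z u\) at all points of \(A\) on these two lines.
For any vertex \(a\), the point \(b\) lies on one of them.
Hence the restriction of \(\delta_a\) to \(\Z u\) does not depend on the vertex \(a\).
As \(u\) was arbitrary, the proposition follows.
\end{proof}

This completes the proof of Theorem~\ref{main}.

\end{document}
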